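\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\wh}{\widehat}
\newcommand{\kk}{{\bf k}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\GT}{\widehat{\on{GT}}}
\newcommand{\NS}{{\rm I}\!\Gamma}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sg}{{\mathsf g}}
\newcommand{\eop}{\hfill\qed\medskip}

\begin{document}

\title[$\GT$ and Teichm\"uller groupoids in all genera]{The
Grothendieck--Teichm\"uller group and Teichm\"uller groupoids in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
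\maketitle

\begin{abstract}
We prove that the profinite Grothendieck--Teichm\"uller group is the
automorphism group of the tower of profinite Teichm\"uller groupoids of all
genera. On the way, we show that the two additional relations of Nakamura and
Schneps hold for every element of this group. We also show that the Galois
action on the relative completions of these groupoids factors through the
proalgebraic Grothendieck--Teichm\"uller group exactly when the genus is not 1.
\end{abstract}

\section*{Introduction and main results}

For $2g-2+n>0$, let $T_{g,n}$ be the Teichm\"uller groupoid of type $(g,n)$,
whose objects are the maximally degenerate curves. We use its framed version,
in which each marked point carries a tangent vector; the unframed groupoid is
a quotient of it. Gluing curves and erasing marked points organize the
profinite completions $\wh T_{g,n}$ into a tower $\wh T$, on which the Galois
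group $G_\QQ$ acts. Following Grothendieck \cite{Gr}, Drinfeld \cite{Dr}
suggested that the automorphism group of this tower should be his group $\GT$.

In genus 0, Schneps \cite{Sch} proved that the Galois action on $\wh T_{0,n}$
factors through $\GT$. Enriquez \cite{En} gave a categorical proof, together
with prounipotent and graded versions. In positive genus, actions of
\emph{subgroups} of $\GT$, defined by additional relations, were constructed in
\cite{LNS1,HLS,NS}. The subgroup $\NS$ of Nakamura and Schneps contains $G_\QQ$,
and it was recently shown in \cite{BR} to act on a modular operad of surface
groupoids. For the whole group $\GT$, Lochak, Nakamura and Schneps \cite{LNS2}
constructed an action on the profinite mapping class groups with at most one
marked point. Boggi \cite{Bo} constructed outer actions on all profinite
mapping class groups, and identified $\GT$ with the automorphism group of the
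tower of procongruence groups and outer homomorphisms. These are actions on
groups rather than on the tower of groupoids, and \cite{LNS2} records as
unknown whether the additional relations define a proper subgroup of $\GT$.

Our first result confirms Drinfeld's suggestion. As in genus 0, automorphisms
are required to fix the base points (Definition \ref{def:aut}).

\begin{theorem}\label{thm:1}
Restriction to genus 0 is an isomorphism $\on{Aut}(\wh T)\to\GT$. In
particular, for all $(g,n)$, the morphism $G_\QQ\to\on{Aut}(\wh T_{g,n})$
factors as $G_\QQ\to\GT\to\on{Aut}(\wh T_{g,n})$.
\end{theorem}

The action is given by the formulas (\ref{twist}), (\ref{flip}) and
(\ref{torus}) below, which are those found for $\NS$ in \cite{NS}. The
congruence subgroup property is not used.

The main new input is that $\NS$ is all of $\GT$. For $(\lambda,f)\in\GT$, there
is a unique $\sg\in\wh F_2$ with $f(X,Y)=\sg(Y,X)^{-1}\sg(X,Y)$ (\cite{LS}), and
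$\rho_2\in\wh\ZZ$ is defined by $\sg\equiv(XY)^{\rho_2}$ modulo commutators. Let
$\tau_i$ be the standard generators of the braid group $B_3$, or of the full
mapping class group $\Gamma_{0,[5]}$ of the sphere with five points. Set
$x_{i,i+1}=\tau_i^2$ and $x_{51}=(\tau_2\tau_3)^3$. Then $\NS$ is defined by the
relations
\begin{align}
f(\tau_1\tau_3,\tau_2^2)&=\sg(x_{45},x_{51})f(x_{12},x_{23})f(x_{34},x_{45})
&&\text{in }\wh\Gamma_{0,[5]},\tag{III$'$}\\
f(\tau_1,\tau_2^4)&=\tau_2^{8\rho_2}f(\tau_1^2,\tau_2^2)\tau_1^{4\rho_2}
(\tau_1\tau_2)^{-6\rho_2}&&\text{in }\wh B_3.\tag{IV}
\end{align}

\begin{theorem}\label{thm:2}
Every element of $\GT$ satisfies {\rm(III$'$)} and {\rm(IV)}. Hence $\NS=\GT$.
\end{theorem}

In particular, the actions constructed in \cite{NS,BR} are actions of $\GT$.

We then turn to proalgebraic completions. Let $T_{g,n}(-)$ be the completion of
$T_{g,n}$ relative to the symplectic representation; for $g=0$, this is the
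prounipotent completion. Let $\on{GT}(-)$ and $\on{GRT}(-)$ be the proalgebraic
and the graded Grothendieck--Teichm\"uller groups over $\QQ$.

\begin{theorem}\label{thm:3}
1) The group $\on{GT}(-)$ acts algebraically on all the $T_{g,n}(-)$ with
$g\neq1$, compatibly with the operations between them, in such a way that for
every prime $l$ the action of $G_\QQ$ on $T_{g,n}(\QQ_l)$ factors through
$G_\QQ\to\on{GT}(\QQ_l)$.

2) For no $n$ and no $l$ does the action of $G_\QQ$ on $T_{1,n}(\QQ_l)$ factor
through an algebraic action of $\on{GT}(-)_{\QQ_l}$.
\end{theorem}

\begin{corollary}\label{cor:4}
For $g\neq1$, there are $\ZZ$-graded proalgebraic groupoids $T^{gr}_{g,n}(-)$
with an action of $\on{GRT}(-)$, such that each Drinfeld associator over a
field $\kk$ gives isomorphisms $T_{g,n}(-)_\kk\to T_{g,n}^{gr}(-)_\kk$
compatible with the operations and with the actions of $\on{GT}(-)$ and
$\on{GRT}(-)$.
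\end{corollary}

Theorem \ref{thm:3}, 1) and Corollary \ref{cor:4} use the recent proof of the
Deligne--Drinfeld conjecture \cite{OAI,Wi}; the other results do not. We do not
determine the automorphism group of the tower of profinite groups and
\emph{outer} homomorphisms considered in \cite{Bo}, and we obtain nothing on the
surjectivity of $G_\QQ\to\GT$.

\section{Teichm\"uller groupoids}\label{sec:1}

\subsection{Marked surfaces}

A \emph{surface} $S$ is compact, connected and oriented, with $\chi(S)<0$ and
with a base point on each boundary circle. If it has genus $g$ and $n$ boundary
circles, we set $d(S):=3g-3+n$. Mapping classes preserve the orientation and the
set of base points. They form a group $\tilde\Gamma(S)$, and $\Gamma(S)$ is the
subgroup preserving each boundary circle. A \emph{curve} is an isotopy class of
essential nonperipheral simple closed curves. We write $t_a$ for the Dehn twist
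about a curve or boundary circle $a$. Products are compositions of maps, and in
the plane, twists and half-twists turn the inner disc counterclockwise. We use
\cite{FM} for standard facts on these groups.

A \emph{marking} of $S$ is an isotopy class of pairs formed by a pants
decomposition $P$ and an embedded graph, which meets each pair of pants in a
tripod with one end on each boundary circle. The ends on $\partial S$ are the
base points. Let $M(S)$ be the set of markings, and let $M_a(S)$ be the subset of
those for which $a\in P$.

The objects of $T_{g,n}$ are the pairs $(S,m)$ with $S$ of type $(g,n)$ and
$m\in M(S)$. The morphisms $(S,m)\to(S',m')$ are all the mapping classes
$S\to S'$; we call \emph{tautological} those which take $m$ to $m'$. Up to
tautological morphisms, the objects are the trivalent ribbon graphs of first
Betti number $g$ with $n$ legs. We obtain $\wh T_{g,n}$ by extending the sets of
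morphisms along $\Gamma(S')\to\wh\Gamma(S')$.

\subsection{The tower and its automorphisms}

There are two kinds of operations. \emph{Gluing} identifies two boundary circles,
of one surface or of two, so that the base points match. \emph{Capping} attaches
a disc to a boundary circle, provided that the result has $\chi<0$. It deletes a
leg of the graph, and the pair of pants which has become an annulus is absorbed.

\begin{definition}\label{def:aut}
An endomorphism of $\wh T$ is a collection $F$ of continuous endofunctors of the
$\wh T_{g,n}$ which fix the objects and the tautological morphisms, preserve the
bijection of boundary circles underlying each morphism, and commute with gluing
and capping. The invertible ones form the group $\on{Aut}(\wh T)$.
\end{definition}

After numbering the boundary circles, $\wh T_{g,n}$ is the geometric fundamental
groupoid of the moduli stack of curves with $n$ tangent vectors, based at the
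rational tangential points attached to ribbon graphs in \cite{IN}. The operations
come from Knudsen's morphisms, which are defined over $\QQ$. This gives the
Galois action $G_\QQ\to\on{Aut}(\wh T)$.

For an endomorphism $F$, let $c_S(m',m)\in\wh\Gamma(S)$ be the image by $F$ of
$\on{id}_S:(S,m)\to(S,m')$. These elements satisfy:
\begin{enumerate}
\item[(a)] $c_S(m'',m')c_S(m',m)=c_S(m'',m)$;
\item[(b)] $c_{S'}(\gamma m',\gamma m)=\gamma c_S(m',m)\gamma^{-1}$ for any mapping
class $\gamma:S\to S'$;
\item[(c)] the value of $c$ on a pair of glued markings is the image of its value
before gluing (the product of the two images, if two surfaces are glued);
\item[(d)] the value of $c$ on a pair of capped markings is the image of its value
before capping.
\end{enumerate}
We call a family satisfying (a)--(d) a \emph{system}. Conversely, a system
defines an endomorphism by $F(\gamma):=c(m',\gamma m)\gamma$ for
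$\gamma:(S,m)\to(S',m')$. So endomorphisms and systems are the same thing. We
write $F_m(\gamma):=c(m,\gamma m)\gamma$ for the endomorphism induced on the
automorphism group of $(S,m)$.

\subsection{Moves}\label{sec:moves}

Let $m,m'$ be markings of a pair of pants with boundary circles $1,2,3$. In the
annulus obtained by capping the circle other than $i,j$, the arc given by $m'$ is
the image of the arc given by $m$ under a power $n_{ij}$ of the twist. Define
$v(m,m')\in(\frac12\ZZ)^3$ by $v_i+v_j=n_{ij}$. If $m,m'$ induce the same cyclic
order on $\{1,2,3\}$, then $v$ is integral and $m'=t_1^{v_1}t_2^{v_2}t_3^{v_3}m$.
Otherwise all the $v_i$ belong to $\frac12+\ZZ$.

If $m,m'\in M(S)$ have the same pants decomposition $P$, we cut along $P$ and add
the contributions of all the pairs of pants. This gives a vector $v(m,m')$
indexed by $P\cup\pi_0(\partial S)$. One has
\[
v(m,m'')=v(m,m')+v(m',m''),\qquad v(\gamma m,\gamma m')=\gamma v(m,m'),
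\]
and $v(m,t_am)$ is the basis vector indexed by $a$.

If $a\in P$ lies between two distinct pairs of pants, their union is a four-holed
sphere, in which the graph is an H-shaped tree. The \emph{flip} at $a$ replaces
this tree by the other trivalent tree with the same thickening, and replaces $a$
by the curve $b$ dual to the new edge.

Given $\lambda\in1+2\wh\ZZ$ and $f\in\wh F_2$, we consider the conditions
\begin{align}
c(m,m')&=\prod_a t_a^{(\lambda-1)v(m,m')_a}
&&\text{if $m,m'$ have the same $P$},\label{twist}\\
c(m',m)&=f(t_a,t_b)&&\text{if $m'$ is the flip of $m$ from $a$ to $b$}.\label{flip}
\end{align}

Any two pants decompositions of $S$ are connected by moves of two types
(\cite{HT,HLS}). One replaces a curve by another meeting it twice in a four-holed
sphere, and is realized by a flip of a suitable marking. The other replaces a
curve by another meeting it once in a one-holed torus. So a family satisfying
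(a)--(c), (\ref{twist}) and (\ref{flip}) is determined by its values on the
one-holed torus, and in genus 0 it is determined by $(\lambda,f)$.

\begin{lemma}\label{lem:cap}
If $f$ lies in the closed commutator subgroup $\wh F_2'$, then {\rm(a)--(c)},
{\rm(\ref{twist})} and {\rm(\ref{flip})} imply {\rm(d)}.
\end{lemma}

{\em Proof.} It suffices to check (d) on moves. For (\ref{twist}), it follows from
the definition of $v$. If the capped circle bounds the four-holed sphere of a
flip, then $m$ and $m'$ become equal; the images of $t_a,t_b$ commute, so
$f(t_a,t_b)$ maps to 1. Any other flip, and any move in a one-holed torus,
remains a move of the same kind, and (c) applies. \eop

\section{Consequences of the pentagon relation}\label{sec:2}

\subsection{The group $\GT$}

Recall from \cite{Dr} that $\GT$ consists of the pairs
$(\lambda,f)\in\wh\ZZ^\times\times\wh F_2'$ for which $X\mapsto X^\lambda$,
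$Y\mapsto f^{-1}Y^\lambda f$ is an automorphism of $\wh F_2$, and which satisfy
$f(X,Y)f(Y,X)=1$, the hexagon relation and the pentagon relation. To write the
latter, view the pure braid group $P_4$ as that of a disc with four points on the
real axis, labelled $0,1,2,3$ from left to right. Let $x_I$ be the twist about the
circle enclosing an interval $I$ of labels. The relation is
\begin{equation}\label{pent}
f(x_{01},x_{123})f(x_{012},x_{23})
=f(x_{12},x_{23})f(x_{012},x_{123})f(x_{01},x_{12}).
\end{equation}
As $f\in\wh F'_2$, we have $f(ac,b)=f(a,b)$ whenever $c$ commutes with $a$ and $b$.

Fix $(\lambda,f)\in\GT$. The elements $X^2,Y,XYX^{-1}$ freely generate an open
subgroup of index 2 of $\wh F_2$, which contains $f$. So there is a unique
$h\in\wh F_3$ such that
\[
f(X,Y)=h(X^2,Y,XYX^{-1}).
\]
Since $f\in\wh F_2'$, there is $\rho\in\wh\ZZ$ such that
$h(A,B,C)\equiv B^\rho C^{-\rho}$ modulo commutators.

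\subsection{Lifting the pentagon to a double cover}

\begin{proposition}\label{prop:dual}
1) $h(A,B,1)=B^\rho f(A,B)$.

2) In the profinite completion of $\langle A,B,C,D\,|\,CADB=1\rangle$, we have
\[
h(A,B,C)=B^{2\rho}\,h(B,A,D)^{-1}A^{2\rho}.
\]
\end{proposition}

These are profinite forms of the distribution relation and of Broadhurst duality.
Their prounipotent analogues were derived from the mixed pentagon relation in
\cite{EF} and \cite{Hi}, respectively. Passing to configuration spaces of covers
in order to study $\GT$ is also the idea of \cite{Ts}.

\medskip
{\em Proof.} Put the point $0$ at the origin and take the double cover
$z\mapsto z^2$. It has seven marked points on the real axis, labelled
$\bar3,\bar2,\bar1,0,1,2,3$ from left to right. Lifting diffeomorphisms, by the
identity on the boundary, defines a morphism $L:P_4\to B_7$.

For a set $I$ of labels, join its points in increasing order by arcs in the lower
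(resp., upper) half-plane. Let $t^-_I$ (resp., $t_I^+$) be the twist about the
boundary of a neighborhood of this path; we omit the sign if $I$ is an interval.
The element $L(x_{01})$ is the counterclockwise half-turn of the disc containing
$\bar1,0,1$, and $L(x_{012})$ is that of the disc containing $\bar2,\ldots,2$. The
other $x_I$ lift to products of two twists. Four of the terms $f(X,Y)$ of
(\ref{pent}) are thus mapped to $h$ evaluated on the following pure braids:
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|ccc}
(X,Y)&L(X^2)&L(Y)&L(XYX^{-1})\\ \hline
(x_{01},x_{123})&t_{\bar101}&t_{\bar3\bar2\bar1}t_{123}&t^-_{\bar3\bar21}t^+_{\bar123}\\
(x_{012},x_{23})&t_{\bar2\bar1012}&t_{\bar3\bar2}t_{23}&t^-_{\bar32}t^+_{\bar23}\\
(x_{012},x_{123})&t_{\bar2\bar1012}&t_{\bar3\bar2\bar1}t_{123}&t^-_{\bar312}t^+_{\bar2\bar13}\\
(x_{01},x_{12})&t_{\bar101}&t_{\bar2\bar1}t_{12}&t^-_{\bar21}t^+_{\bar12}
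\end{array}
\]
The remaining term $f(x_{12},x_{23})$ is mapped to
$f(t_{\bar2\bar1}t_{12},t_{\bar3\bar2}t_{23})$. So (\ref{pent}) gives an identity
in $\wh P_7$, in which we may erase points.

1) Keep only the points $1,2,3$. We get
\[
h(1,t_{123},t_{23})\,h(t_{12},t_{23},1)
=f(t_{12},t_{23})\,h(t_{12},t_{123},t_{12})\,h(1,t_{12},1).
\]
As $t_{123}$ is central, this reads
$t_{23}^{-\rho}h(t_{12},t_{23},1)=f(t_{12},t_{23})$. Since $t_{12},t_{23}$ generate
a free profinite group, 1) follows.

2) Keep only $\bar3,0,1,2$, and collapse the boundary of the disc to a fifth point
$\infty$. Set $A:=t_{01}$, $B:=t_{12}$, $C:=t^-_{\bar31}$. In the completed pure
mapping class group $\wh\Gamma_{0,5}$, we get
\begin{equation}\label{five}
h(A,B,C)\,h(t_{012},1,t^-_{\bar32})=h(t_{012},B,t^-_{\bar312})\,h(A,B,1).
\end{equation}
Let $\nu$ be an orientation-preserving involution of the sphere which reverses the
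real circle, fixes the point $1$, and exchanges $0\leftrightarrow2$ and
$\bar3\leftrightarrow\infty$. It exchanges the two half-planes. Its action by
conjugation therefore satisfies
\[
\nu(A)=B,\qquad\nu(t_{012})=t_{012},\qquad
\nu(t^-_{\bar32})=t^+_{0\infty}=t^-_{\bar312}.
\]
Set $K:=h(t_{012},1,t^-_{\bar32})$. As $B$ commutes with $t_{012}$ and
$t^-_{\bar312}$, the first factor on the right of (\ref{five}) is $B^\rho\nu(K)$,
and $B$ commutes with $\nu(K)$. By 1), (\ref{five}) becomes
\[
B^{-2\rho}h(A,B,C)=\nu(K)f(A,B)K^{-1}.
\]
Since $f(B,A)=f(A,B)^{-1}$, the involution $\nu$ takes the right side to its
inverse. Setting $D:=\nu(C)$, we obtain
$B^{-2\rho}h(A,B,C)=(A^{-2\rho}h(B,A,D))^{-1}$.

It remains to identify the group. The lantern relation gives
$t_{\bar30}CA=t_{\bar301}=t_{2\infty}$. As $\nu$ exchanges $t_{\bar30}$ and
$t_{2\infty}$, we get $CA=t_{\bar30}^{-1}t_{2\infty}=(DB)^{-1}$. Finally, $A,B,C$
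freely generate the kernel $F_3$ of the split surjection
$\Gamma_{0,5}\to\Gamma_{0,4}$ which erases the point 1, so $\wh F_3$ embeds in
$\wh\Gamma_{0,5}$. \eop

\begin{corollary}\label{cor:B2}
Let $G:=\langle\sigma,y\,|\,(\sigma y)^2=(y\sigma)^2\rangle$ and
$z:=(\sigma y)^2$. In $\wh G$, we have
\begin{align}
f(\sigma,y^2)&=y^{4\rho}f(\sigma^2,y)\sigma^{4\rho}z^{-2\rho},\label{four}\\
f(\sigma,y)&=y^{2\rho}f(\sigma^2,y)\sigma^{2\rho}z^{-\rho}.\label{fourbis}
\end{align}
\end{corollary}

{\em Proof.} The element $z$ is central. The degree morphism $\wh G\to\wh\ZZ$,
$\sigma,y\mapsto1$, is injective on $z^{\wh\ZZ}$, and all four sides have degree 0.
So it suffices to work modulo $z$.

For (\ref{four}), take
$(A,B,C,D)=(\sigma^2,y^2,\sigma y^2\sigma^{-1},y\sigma^2y^{-1})$ in Proposition
\ref{prop:dual}. Then $CADB=z^2$, $h(A,B,C)=f(\sigma,y^2)$ and
$h(B,A,D)=f(y,\sigma^2)$.

For (\ref{fourbis}), take $(A,B,C,D)=(\sigma^2,y,\sigma y\sigma^{-1},1)$. Then
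$CADB=z$, $h(A,B,C)=f(\sigma,y)$ and $h(B,A,1)=\sigma^{2\rho}f(y,\sigma^2)$. \eop

\subsection{Proof of Theorem \ref{thm:2}}

In $\Gamma_{0,[5]}$, let $\theta:=(\tau_1\tau_3\tau_2)^2$ be the half-twist on the
first four points. Then $\theta^2=1$ and $\theta\tau_i\theta=\tau_{4-i}$ for
$i=1,2,3$. Moreover, $x_{45}=(\tau_1\tau_2)^3$, $\theta x_{45}\theta=x_{51}$ and
$(\tau_3x_{45})^2=x_{12}$.

The braids on $0,1,2,3$ whose permutation fixes $0$ form the Artin group of type
$B_3$ (\cite{KP}). It is generated by $x_{01}$ and the half-twists $s_1,s_2$ on
$\{1,2\}$ and $\{2,3\}$, with relations
\[
(x_{01}s_1)^2=(s_1x_{01})^2,\qquad x_{01}s_2=s_2x_{01},\qquad s_1s_2s_1=s_2s_1s_2.
\]
So $x_{01}\mapsto\theta$, $s_i\mapsto\tau_i$ defines a morphism from this group to
$\Gamma_{0,[5]}$. It takes $x_{012}=(x_{01}s_1)^2$ to $\tau_1\tau_3$, and $x_{123}$
to $x_{45}$. The image of (\ref{pent}) is
\[
f(\theta,x_{45})f(\tau_1\tau_3,\tau_2^2)
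=f(x_{12},x_{23})f(\tau_1\tau_3,x_{45})f(\theta,x_{12}).
\]
Here $f(\theta,x_{45})=h(1,x_{45},x_{51})$ and
$f(\theta,x_{12})=h(1,x_{12},x_{34})=x_{12}^\rho x_{34}^{-\rho}$. By (\ref{fourbis}),
\[
f(\tau_1\tau_3,x_{45})=f(\tau_3,x_{45})
=x_{45}^{2\rho}f(x_{34},x_{45})x_{34}^\rho x_{12}^{-\rho}.
\]
As $x_{45}$ commutes with $x_{12}$ and $x_{23}$, we obtain (III$'$) with $\sg$
replaced by $\sg'(X,Y):=h(1,X,Y)^{-1}X^{2\rho}$.

The left side of this identity commutes with $\theta$. Comparing the right side
with its conjugate by $\theta$, we get
\[
\sg'(x_{51},x_{45})^{-1}\sg'(x_{45},x_{51})
=f(x_{34},x_{23})f(x_{12},x_{51})f(x_{45},x_{34})f(x_{23},x_{12}).
\]
By the pentagon relation for the points $1,2,3,4$, this equals $f(x_{45},x_{51})$.
Since $x_{45},x_{51}$ generate a free profinite group, $\sg'=\sg$. This proves
(III$'$). It also shows that $\rho=\rho_2$, because $\sg'\equiv(XY)^\rho$. Relation
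(IV) is now (\ref{four}) for $\sigma=\tau_1$, $y=\tau_2^2$, $z=(\tau_1\tau_2)^3$.
\eop

\section{Systems in genus 0 and 1}\label{sec:3}

\subsection{Genus 0}

Marked surfaces of genus 0, with one boundary circle chosen as the root and the
others numbered, form under gluing the operad of parenthesized framed braids. Its
suboperad ${\bf PaB}$ of parenthesized braids is generated by the braiding $\beta$
and by the associativity morphism, which is a flip. We use two known facts.

First, $\GT$ is the group of automorphisms of $\wh{\bf PaB}$ fixing the objects
(\cite{Dr,BN,Ho}). The element $(\lambda,f)$ takes $\beta$ to
$\beta(\beta^2)^{(\lambda-1)/2}$, and multiplies the associativity morphism by
$f(x_{12},x_{23})$. Second, this action extends to the framed operad, the twist of
a strand being raised to the power $\lambda$ (\cite{En,BHR}). We compose in $\GT$
in the order which makes these left actions.

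\begin{proposition}\label{prop:zero}
1) For $(\lambda,f)\in\GT$, there is a family $c_S$, indexed by the surfaces of
genus 0, satisfying {\rm(a)--(c)}, {\rm(\ref{twist})} and {\rm(\ref{flip})}.

2) The system of any $F\in\on{Aut}(\wh T)$ satisfies {\rm(\ref{twist})} and
{\rm(\ref{flip})} for a unique $(\lambda,f)\in\GT$, and $F\mapsto(\lambda,f)$ is a
group morphism.
\end{proposition}

{\em Proof.} 1) For each choice of a root, the action on the framed operad gives
a cocycle $c_S$. On a pair of pants with root 3, we have
$\beta^2=t_1^{-1}t_2^{-1}t_3$ and $v(m,\beta m)=(-\frac12,-\frac12,\frac12)$. So
(\ref{twist}) holds for $m'=t_1m$, $t_2m$, $\beta m$. As $t_1,t_2,\beta$ generate a
group acting transitively on markings, (\ref{twist}) always holds. A flip is an
associativity morphism or its inverse, and $x_{12},x_{23}$ differ from $t_a,t_b$ by
central factors. So (\ref{flip}) holds. These two formulas determine $c_S$ and do
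not involve the root. Hence $c_S$ is independent of the root and satisfies (b) and
(c).

2) On a pair of pants, $F_m$ induces an endomorphism of $\wh\ZZ^3$ which is
independent of $m$ and commutes with permutations. So
$F_m(t_1)=t_1^\lambda(t_2t_3)^\kappa$ for some $\lambda,\kappa$. Glue two pairs of
pants along $a$, and compute $F_m(t_a)$ from both sides. This gives
$(t_1t_2)^\kappa=(t_3t_4)^\kappa$ in the four-holed sphere, so $\kappa=0$.

On a pair of pants, $\delta(m,m'):=c(m,m')^2\prod_it_i^{-2(\lambda-1)v(m,m')_i}$
then satisfies (a) and (b), and is trivial when $m,m'$ induce the same cyclic
order. For opposite cyclic orders, it thus depends only on the order induced by
$m$. It is invariant under cyclic permutations of the circles, so it is a power of
$t_1t_2t_3$. A transposition takes it to its inverse, so it is trivial. Hence
$\lambda\in1+2\wh\ZZ$ and (\ref{twist}) holds.

Now let $m'$ be the flip of $m$ on a four-holed sphere, where $a$ encloses the
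circles $1,2$ and $b$ encloses $2,3$. The mapping class group is
$\langle t_a,t_b\rangle\times\ZZ^4$. Write $c(m',m)=f(t_a,t_b)\prod_it_i^{n_i}$,
with $f\equiv X^pY^q$ modulo commutators. By (d), capping any circle kills this
element. Capping $1$, $2$ and $3$ gives
\[
n_2+p=n_3=n_4+q=0,\quad n_1+p=n_3+q=n_4=0,\quad n_1=n_2+q=n_4+p=0.
\]
So all the $n_i$ vanish and $f\in\wh F_2'$. All flips on four-holed spheres are
diffeomorphic, so (\ref{flip}) holds. It follows that $F$ preserves
$\wh{\bf PaB}$. So does $F^{-1}$, and therefore $(\lambda,f)\in\GT$. \eop

\subsection{Cutting along a curve}\label{sec:cut}

For the rest of this section, we fix $(\lambda,f)\in\GT$. A \emph{system of level
$k$} is a family $c_S$, indexed by the surfaces with $d(S)\leq k$, satisfying
(a)--(c) in this range, and satisfying (\ref{twist}).

Suppose that such a family is given, that $d(S)=k+1$, and that $x$ is a curve on
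$S$. Markings $m,m'\in M_x(S)$ lift to the surface cut along $x$, whose components
have $d\leq k$. Let $c_x(m',m)\in\wh\Gamma(S)$ be the image of the value of $c$ on
these lifts. A lift is unique up to a power of $t_{x^+}t_{x^-}^{-1}$, where
$x^\pm$ are the two copies of $x$. By (\ref{twist}), changing the lift does not
change $c_x(m',m)$.

The maps $c_x$ satisfy (a), and
$c_{\gamma x}(\gamma m',\gamma m)=\gamma c_x(m',m)\gamma^{-1}$. By (c), $c_x$ and
$c_y$ agree on $M_x(S)\cap M_y(S)$, since both are computed by cutting along
$x\cup y$. Extending the system to $S$ means finding $c_S$ which satisfies (a) and
(b) and restricts to $c_x$ for every $x$.

\subsection{An automorphism of $\wh B_4$}

In $B_4=\langle\sigma_1,\sigma_2,\sigma_3\rangle$, set
\[
\eta:=(\sigma_1\sigma_2)^3,\qquad
\Delta:=\sigma_1\sigma_3\cdot\sigma_2\sigma_1\sigma_3\sigma_2,
\]
and in $\wh B_4$, set $w:=f(\eta,\sigma_3^2)$ and $u:=f(\eta^2,\sigma_3)$.

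\begin{lemma}\label{lem:phi}
There is an automorphism $\varphi$ of $\wh B_4$ such that
\begin{equation}\label{torus}
\varphi(\sigma_1)=\sigma_1^\lambda,\qquad
\varphi(\sigma_2)=\sigma_1^{-8\rho}f(\sigma_1^2,\sigma_2^2)^{-1}\sigma_2^\lambda
f(\sigma_1^2,\sigma_2^2)\sigma_1^{8\rho},
\end{equation}
\[
\varphi(\eta)=\eta^\lambda,\qquad\varphi(\sigma_3)=u^{-1}\sigma_3^\lambda u,
\qquad\varphi(\Delta)=u^{-1}\Delta^\lambda u.
\]
\end{lemma}

{\em Proof.} Let $\psi$ be Drinfeld's automorphism of $\wh B_4$, attached to the
parenthesization $((\bullet\bullet)\bullet)\bullet$. It satisfies
\[
\psi(\sigma_1)=\sigma_1^\lambda,\qquad\psi(\eta)=\eta^\lambda,\qquad
\psi(\sigma_2)=f(\sigma_1^2,\sigma_2^2)^{-1}\sigma_2^\lambda f(\sigma_1^2,\sigma_2^2).
\]
The automorphism attached to $(\bullet\bullet)(\bullet\bullet)$ is
$\on{Ad}(w)\circ\psi$. It raises $\sigma_1$, $\sigma_3$ and the braiding
$\sigma_2\sigma_1\sigma_3\sigma_2$ of the two blocks to the power $\lambda$ (see
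\cite{LNS2}, Section 2). This braiding commutes with $\sigma_1\sigma_3$, so
$\on{Ad}(w)\circ\psi$ takes $\Delta$ to $\Delta^\lambda$.

Set $\varphi:=\on{Ad}(\eta^{4\rho}\sigma_1^{-8\rho})\circ\psi$. As $\eta$ commutes
with $\sigma_1$ and $\sigma_2$, the formulas for $\sigma_1,\sigma_2,\eta$ hold. We
have $(\sigma_3\eta)^2=(\eta\sigma_3)^2=\sigma_1^2\Delta^2$, so (\ref{four})
applies to $(\sigma,y)=(\sigma_3,\eta)$. Taking inverses, it gives
$u=(\sigma_1^2\Delta^2)^{2\rho}\sigma_3^{-4\rho}w\eta^{-4\rho}$. Therefore
\[
u\,\eta^{4\rho}\sigma_1^{-8\rho}=\Delta^{4\rho}(\sigma_1\sigma_3)^{-4\rho}w.
\]
Both $\Delta^2$ and $\sigma_1\sigma_3$ commute with $\sigma_3$ and with $\Delta$.
So $\on{Ad}(u)\circ\varphi$ raises $\sigma_3$ and $\Delta$ to the power $\lambda$.
\eop

\subsection{The one-holed torus}

Let $\Sigma$ be a one-holed torus. There is only one trivalent ribbon graph of this
type, and it has no nontrivial automorphism. So $\Gamma(\Sigma)$ acts simply
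transitively on $M(\Sigma)$. Choose a marking $m$. Let $\sigma_1$ be the twist
about its pants curve, and $\sigma_2$ the twist about the cycle of its graph. Then
$\Gamma(\Sigma)=B_3$, and $\eta^2$ is the boundary twist. As $\varphi$ preserves
$\wh B_3\subset\wh B_4$, we may set
\[
c_\Sigma(\gamma m,\gamma'm):=\gamma\,\varphi(\gamma^{-1}\gamma')\,\gamma'^{-1}.
\]
This satisfies (a) and (b), does not depend on the choice of $m$, and gives
$F_m=\varphi$.

Here (c) amounts to (\ref{twist}). The stabilizer of the pants curve of $m$ is
generated by $\sigma_1$ and $\eta$. As $\eta$ acts trivially on the vectors $v$ and
$\eta^2$ is the boundary twist, $v(m,\eta m)$ is $\frac12$ on the boundary and $0$
on the curve. So (\ref{twist}) follows from $\varphi(\sigma_1)=\sigma_1^\lambda$
and $\varphi(\eta)=\eta^\lambda$. Together with Proposition \ref{prop:zero}, this
gives a system of level 1.

\subsection{The two-holed torus}\label{sec:two}

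Let $S$ be a two-holed torus, with boundary twists $t_1,t_2$. Let $a_1,a_2,a_3$ be
a chain of curves: $a_2$ meets $a_1$ and $a_3$ once, and $a_1,a_3$ are disjoint and
distinct. Set $\sigma_i:=t_{a_i}$. Let $\Sigma$ be a neighborhood of $a_1\cup a_2$,
and $e:=\partial\Sigma$. Then (see \cite{FM,Ge})
\[
\Gamma(S)=B_4\times\langle t_1\rangle,\qquad\eta^2=t_e,\qquad\Delta^2=t_1t_2,
\qquad\tilde\Gamma(S)=\Gamma(S)\rtimes\langle\iota\rangle.
\]
Here $\iota$ is the hyperelliptic involution; it centralizes $B_4$ and exchanges
$t_1$ and $t_2$. Every curve is in the orbit of $a_1$ or of $e$, and every pants
decomposition is in the orbit of $\{a_1,e\}$ or of $\{a_1,a_3\}$. The comparison of
this surface with $B_4$ is also used in \cite{MN,Bo}.

Let $m_1$ be a marking over $\{a_1,a_3\}$ whose graph consists of $a_2$ and of two
legs leaving $a_2$ on the same side. Let $m_0$ be its flip at $a_3$. The graph of
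$m_0$ consists of $a_2$ and of an edge leading to a vertex which carries both legs.
So $m_0$ lies over $\{a_1,e\}$, and the twists attached as above to its restriction
to $\Sigma$ are $\sigma_1,\sigma_2$. By (\ref{flip}),
\begin{equation}\label{u}
c_{a_1}(m_1,m_0)=f(t_e,t_{a_3})=u.
\end{equation}

\begin{lemma}\label{lem:Delta}
$c_{a_1}(m_1,\Delta m_1)=\Delta^{\lambda-1}$.
\end{lemma}

{\em Proof.} Both $\Delta$ and $\iota$ preserve $\{a_1,a_3\}$ and $a_2$. They act by
$-1$ on the homology of the closed torus, so they exchange the two sides of $a_2$.
Hence $\Delta m_1$ and $\iota m_1$ differ by boundary twists. Since $\iota^2=1$, the
vector $v=v(m_1,\iota m_1)$ satisfies $v+\iota v=0$. As $\iota$ fixes $a_1$ and
$a_3$, it vanishes on these curves, and so does $v(m_1,\Delta m_1)$. Since $\Delta$
preserves each boundary circle and $\Delta^2=t_1t_2$, the latter vector is $\frac12$
on both boundary circles. Now apply (\ref{twist}). \eop

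\begin{proposition}\label{prop:two}
The system of level 1 extends to $S$.
\end{proposition}

{\em Proof.} We first extend $\varphi$ to a morphism from $\tilde\Gamma(S)$ to its
profinite completion, by
\[
\varphi(t_1):=t_1^\lambda,\qquad\varphi(\iota):=c_e(m_0,\iota m_0)\,\iota.
\]
The vector $v=v(m_0,\iota m_0)$ satisfies $v+\iota v=0$, so $c_e(m_0,\iota m_0)$ is
a power of $t_1t_2^{-1}$. Moreover, $\varphi(\Delta^2)=\Delta^{2\lambda}$, so
$\varphi(t_2)=t_2^\lambda$. The relations of $\tilde\Gamma(S)$ are therefore
preserved.

We claim that for $x\in\{a_1,e\}$, and for $\gamma\in\tilde\Gamma(S)$ fixing $x$,
\begin{equation}\label{stab}
\varphi(\gamma)=c_x(m_0,\gamma m_0)\,\gamma.
\end{equation}
Both sides are multiplicative in $\gamma$, so it suffices to check generators. The
stabilizer of $e$ is generated by $\sigma_1,\sigma_2,t_1,t_2,\iota$, for which
(\ref{stab}) holds by construction. The stabilizer of $a_1$ is generated by
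$\sigma_1,\eta,t_1,t_2,\iota$ and $\sigma_3$. The first five of these also fix $e$,
so they are covered by the previous case. For $\sigma_3$, (\ref{u}) and
(\ref{twist}) give
\[
c_{a_1}(m_0,\sigma_3m_0)\,\sigma_3
=u^{-1}\,c_{a_1}(m_1,\sigma_3m_1)\,\sigma_3\,u
=u^{-1}\sigma_3^\lambda u=\varphi(\sigma_3).
\]
This proves the claim.

For a curve $x$ and $m\in M_x(S)$, choose $\gamma$ with $\gamma x\in\{a_1,e\}$ and
set
\[
W_x(m):=\varphi(\gamma)^{-1}c_{\gamma x}(m_0,\gamma m)\,\gamma\in\wh\Gamma(S).
\]
By (\ref{stab}), this does not depend on $\gamma$. For all
$\gamma\in\tilde\Gamma(S)$ and $m,m'\in M_x(S)$, we have
\begin{equation}\label{W}
W_{\gamma x}(\gamma m)=\varphi(\gamma)W_x(m)\gamma^{-1},\qquad
W_x(m')^{-1}W_x(m)=c_x(m',m).
\end{equation}

Let us show that $W_x(m)=W_y(m)$ when $m$ lies over $\{x,y\}$. By (\ref{W}), and
since $c_x=c_y$ over $\{x,y\}$, it suffices to check this for $m_0$ and $m_1$. We
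have $W_{a_1}(m_0)=W_e(m_0)=1$ and $W_{a_1}(m_1)=u^{-1}$. As $\Delta a_3=a_1$,
Lemmas \ref{lem:Delta} and \ref{lem:phi} give
\[
W_{a_3}(m_1)=\varphi(\Delta)^{-1}c_{a_1}(m_0,\Delta m_1)\,\Delta
=\varphi(\Delta)^{-1}u^{-1}\Delta^\lambda=u^{-1}.
\]
So $W(m):=W_x(m)$ is well defined. By (\ref{W}), $c_S(m',m):=W(m')^{-1}W(m)$
satisfies (a) and (b), and restricts to each $c_x$. \eop

The surfaces with $d\leq2$ have type $(0,3)$, $(0,4)$, $(0,5)$, $(1,1)$ or $(1,2)$.
We have thus constructed a system of level 2.

\section{The action of $\GT$ on the tower}\label{sec:4}

\subsection{Existence}

The next statement is a form of Grothendieck's two-level principle; see
\cite{HLS,BK,BR} for other forms.

\begin{proposition}\label{prop:ext}
For $k\geq2$, every system of level $k$ extends uniquely to level $k+1$.
\end{proposition}

{\em Proof.} Let $d(S)=k+1\geq3$. Let $K$ be the simplicial complex whose vertices
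are the markings of $S$, a finite set of markings being a simplex if it is
contained in some $M_x(S)$. It is covered by the full simplices on the sets
$M_x(S)$. All nonempty intersections of these are contractible, and the nerve of
the cover is the curve complex of $S$. So $K$ is homotopy equivalent to the curve
complex.

By Harer's theorem \cite{Har}, the curve complex is homotopy equivalent to a wedge
of spheres. Their dimension is $n-4$ if $g=0$, $2g-2$ if $n=0$, and $2g-3+n$
otherwise. This is at least 2 when $d(S)\geq3$. Hence $K$ is connected and simply
connected.

By Subsection \ref{sec:cut}, the $c_x$ assign an element of $\wh\Gamma(S)$ to each
oriented edge of $K$, and (a) holds on each triangle. The product of these elements
along an edge path therefore depends only on the endpoints. This defines the unique
$c_S$ which satisfies (a) and extends the $c_x$. It satisfies (b) by uniqueness.
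\eop

\subsection{Uniqueness}

Let $c$ be a system which is trivial in genus 0. By (c), $c_S(m',m)$ depends only on
the pants decompositions of $m$ and $m'$, and is trivial on flips. Let $a,b$ be
curves on $S$ meeting once, and let $\Sigma$ be a neighborhood of $a\cup b$. Denote
by $s(b,a)\in\wh\Gamma(S)$ the image of $c_\Sigma(m',m)$, where $m\in M_a(\Sigma)$
and $m'\in M_b(\Sigma)$. Then $s(a,b)=s(b,a)^{-1}$. By Subsection \ref{sec:moves},
$c_S$ is trivial as soon as all the $s(b,a)$ are trivial in $\wh\Gamma(S)$.

\begin{lemma}\label{lem:chain}
If $a,b,a'$ is a chain, then $s(b,a)=s(b,a')$.
\end{lemma}

{\em Proof.} We may work in a neighborhood of the chain, which is a two-holed torus.
There, $c$ is trivial on pairs of markings sharing a nonseparating curve, since the
cut surface has genus 0. Let $e,e'$ bound neighborhoods of $a\cup b$ and $a'\cup b$.
Apply (a) along the cycle of pants decompositions
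\[
\{a,e\},\quad\{b,e\},\quad\{b,e'\},\quad\{a',e'\},\quad\{a',a\},\quad\{a,e\}.
\]
The first step contributes $s(b,a)$, the third contributes $s(b,a')^{-1}$, and the
others are trivial. \eop

\begin{proposition}\label{prop:uniq}
A system which is trivial in genus 0 is trivial.
\end{proposition}

{\em Proof.} Use the notation of Subsection \ref{sec:two}. By Lemma \ref{lem:chain},
the element $s:=s(a_2,a_1)=s(a_2,a_3)$ lies in the closures of both
$\langle\sigma_1,\sigma_2\rangle$ and $\langle\sigma_2,\sigma_3\rangle$ in $\wh B_4$.
Its permutation fixes 1 and 4, so $s$ or $s\sigma_2$ lies in $\wh P_4$. That element
is fixed by the two retractions of $\wh P_4$ which erase the first and the last
strand. It is therefore a power of $\sigma_2^2$.

So $s(a_2,a_1)=\sigma_2^\kappa$ for some $\kappa\in\wh\ZZ$, and this holds in
$\wh\Gamma(\Sigma)=\wh B_3\subset\wh B_4$. Conjugating by $\sigma_1\sigma_2\sigma_1$,
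we get $s(a_1,a_2)=\sigma_1^\kappa$ from (b). Thus $\sigma_1^\kappa\sigma_2^\kappa=1$,
and taking degrees gives $\kappa=0$. Hence all the $s(b,a)$ are trivial. \eop

\subsection{Proof of Theorem \ref{thm:1}}

Proposition \ref{prop:zero} gives a morphism $\on{Aut}(\wh T)\to\GT$, which is
injective by Proposition \ref{prop:uniq}.

Let $(\lambda,f)\in\GT$. Section \ref{sec:3} and Proposition \ref{prop:ext} give a
family satisfying (a)--(c), (\ref{twist}) and (\ref{flip}) for all surfaces. By Lemma
\ref{lem:cap}, it is a system, so it defines an endomorphism $F$ of $\wh T$. Let $F'$
be the endomorphism attached in the same way to $(\lambda,f)^{-1}$. Then $FF'$ and
$F'F$ are trivial in genus 0, so they are the identity by Proposition
\ref{prop:uniq}. This proves surjectivity.

The Galois action is a morphism $G_\QQ\to\on{Aut}(\wh T)\simeq\GT$. It can be read on
$\wh T_{0,4}$, so it is the morphism of \cite{Dr,Ih2}. \eop

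\begin{remark}
Capping cannot be omitted from Definition \ref{def:aut}. For $\kappa\in\wh\ZZ$, the
family $c(m',m)=\prod_{a\in P'}t_a^\kappa\prod_{a\in P}t_a^{-\kappa}$ satisfies
(a)--(c). It satisfies (d) only if $\kappa=0$.
\end{remark}

\section{Relative completions}\label{sec:5}

\subsection{The proalgebraic tower}

Let $H$ be the first rational homology group of $S$ with all its boundary circles
capped. The relative completion $\cG(S)$ is the Tannakian group of the
finite-dimensional representations of $\Gamma(S)$ whose composition factors come from
algebraic representations of $\on{Sp}(H)$ (\cite{Ha1}). It is an extension of
$\on{Sp}(H)$ by a prounipotent group, whose Lie algebra $\mathfrak u$ satisfies
\begin{equation}\label{H1}
\on{Hom}_{\on{Sp}(H)}(H_1(\mathfrak u),V)=H^1(\Gamma(S),V)
\end{equation}
for every irreducible $V$.

Gluing and capping induce morphisms between these groups. Indeed, the homology $H$ of
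the new surface has a filtration, stable under the mapping class groups of the pieces,
whose quotients are trivial or are the homology groups $H$ of the pieces. Replacing
$\wh\Gamma(S)$ by $\cG(S)$ in Section \ref{sec:1} defines the groupoids $T_{g,n}(-)$.
We define automorphisms of this tower as in Definition \ref{def:aut}, with
``algebraic'' in place of ``continuous''.

These automorphisms form an affine group scheme $\cA$ over $\QQ$. To see this, fix a
Levi factor of $\cG(S)$. Divide $\on{Lie}\cG(S)$ by the closed ideal generated by the
$N$th term of the lower central series of $\mathfrak u$ and by the irreducible
submodules of $\mathfrak u$ of dimension $>N$. This ideal is stable under all
automorphisms. The quotient is finite-dimensional by (\ref{H1}), and $\on{Lie}\cG(S)$
is the inverse limit of these quotients. Since $\on{Sp}(H)$ is simply connected, it
follows that $\on{Aut}\cG(S)$ is proalgebraic. Each $T_{g,n}(-)$ has finitely many
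objects up to tautological morphisms, so its automorphism group is also proalgebraic.
Finally, $\cA$ is defined by closed conditions in the product of these groups.

The proof of Proposition \ref{prop:zero}, 2) applies with $\wh\ZZ$ replaced by any
field $\kk$ of characteristic 0. It gives a morphism $r:\cA\to\on{GT}(-)$, whose
kernel $\cN$ consists of the automorphisms which are trivial in genus 0.

The group $\cG(S)_{\QQ_l}$ is also the continuous relative completion of
$\wh\Gamma(S)$, and $G_\QQ$ acts on it (see \cite{HM}). So we have a morphism
$G_\QQ\to\cA(\QQ_l)$. Its composition with $r$ is the usual morphism
$G_\QQ\to\on{GT}(\QQ_l)$.

\subsection{Rigidity in genus at least 2}

\begin{proposition}\label{prop:rigid}
The group $\cN$ acts trivially on $T_{g,n}(-)$ for $g\geq2$.
\end{proposition}

{\em Proof.} Group schemes in characteristic 0 are reduced, so it suffices to consider
a point of $\cN$ over a field $\kk$. Its system takes values in the groups
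$\cG(S)(\kk)$. The definition of $s(b,a)$ and Lemma \ref{lem:chain} apply without
change.

Let $S$ have genus at least 2, and let $a_1,a_2$ be curves meeting once. Extend them
to a chain $a_1,\ldots,a_5$. By Lemma \ref{lem:chain},
\[
s:=s(a_2,a_1)=s(a_2,a_3)=s(a_4,a_3)=s(a_4,a_5).
\]
So $s$ comes from a neighborhood of $a_4\cup a_5$, which is disjoint from
$a_1\cup a_2$. Hence $s$ commutes with $t_{a_1}$ and $t_{a_2}$.

These two twists generate a group which acts transitively on the ordered pairs of
curves meeting once in a neighborhood of $a_1\cup a_2$. By (b), $s(b,a)=s$ for all
such pairs. For $x:=t_{a_1}a_2$, condition (a) gives
$s(x,a_1)=s(x,a_2)s(a_2,a_1)$, that is, $s=s^2$. So $s=1$, and $c_S$ is trivial. \eop

\subsection{Proof of Theorem \ref{thm:3}}

1) Let $l$ be an odd prime. We first recall why the image of $G_\QQ$ is Zariski dense
in $\on{GT}(-)_{\QQ_l}$. Its Zariski closure surjects onto $\mathbb G_m$, by the
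cyclotomic character. By results of Soul\'e and Ihara \cite{Ih1}, the graded Lie
algebra of the unipotent part of this closure contains, in each odd weight $\geq3$, an
element of $\mathfrak{grt}_1\otimes\QQ_l$ with nonzero term of depth one. By
\cite{OAI,Wi}, completing \cite{Br}, the Lie algebra $\mathfrak{grt}_1$ is free with
one generator in each odd weight $\geq3$. Brackets have no term of depth one, so the
above elements generate $\mathfrak{grt}_1\otimes\QQ_l$. This proves density.

The image of $r$ is a closed subgroup of $\on{GT}(-)$, and its $\QQ_l$-points contain
the image of $G_\QQ$. So $r$ is surjective, and $\on{GT}(-)=\cA/\cN$. The group $\cN$
acts trivially in genus 0 by definition, and in genus $\geq2$ by Proposition
\ref{prop:rigid}. So for $g\neq1$, the action of $\cA$ on $T_{g,n}(-)$ descends to
$\on{GT}(-)$. It is compatible with the operations and with $G_\QQ$, for every $l$,
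because the action of $\cA$ is.

2) The obstruction is the presence of cusp forms in the relative completion of
$\on{SL}_2(\ZZ)$ (see \cite{Ha2}). Let $S$ be a marked surface of genus 1, and set
$V:=\on{Sym}^{10}(H\otimes\QQ_l)$. By (\ref{H1}), the $V$-isotypic part of
$H_1(\mathfrak u)\otimes\QQ_l$ is the finite-dimensional space
\[
E=H^1(\Gamma(S),V)^*\otimes V.
\]
It is stable under all automorphisms of $\cG(S)_{\QQ_l}$.

Inflation embeds $H^1(\on{SL}_2(\ZZ),V)$ in $H^1(\Gamma(S),V)$, compatibly with
$G_\QQ$. Up to a twist, the former space contains Deligne's two-dimensional
representation attached to the cusp form of weight 12 (\cite{De}). This representation
is irreducible (\cite{Ri}). At a maximally degenerate base point, $V$ is an iterated
extension of characters. So the $G_\QQ$-module $E$ has a composition factor of
dimension 2.

On the other hand, $\on{GT}(-)$ is an extension of $\mathbb G_m$ by a prounipotent
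group. Each of its finite-dimensional algebraic representations therefore has a
filtration with one-dimensional quotients. So the action of $G_\QQ$ on $E$ cannot
factor through such a representation. \eop

\section{Graded aspects}

We finally prove Corollary \ref{cor:4}. The scheme $\on{Ass}$ of Drinfeld associators
with invertible parameter is a bitorsor under $\on{GT}(-)$ and $\on{GRT}(-)$, and it
has rational points (\cite{Dr}). For $g\neq1$, let $T^{gr}_{g,n}(-)$ be the twist of
$T_{g,n}(-)$ by this torsor, with respect to the action of Theorem \ref{thm:3}. The
operations commute with $\on{GT}(-)$, so they pass to the twisted groupoids.

The group $\on{GRT}(-)$ acts on $T^{gr}_{g,n}(-)$ through its action on $\on{Ass}$.
Its subgroup $\mathbb G_m$ defines a $\ZZ$-grading, which is preserved by the
operations. By (\ref{twist}), the logarithms of the twists about the curves of a
marking have degree 1 at that marking.

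An associator $\Phi\in\on{Ass}(\kk)$ trivializes the torsor over $\kk$. It thus gives
isomorphisms $T_{g,n}(-)_\kk\to T^{gr}_{g,n}(-)_\kk$ which commute with the operations.
By construction, they intertwine the two actions through the isomorphism
$\on{GT}(-)_\kk\to\on{GRT}(-)_\kk$ attached to $\Phi$. \eop

\end{document}
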